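# Spectral Statistics for Quantum Star Graphs: The Exact Threshold for Random-Matrix Behaviour

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quantum map of a star graph with $N$ bonds whose central scattering matrix $\sigma$ has arbitrary prescribed eigenvalues and random eigenvectors, real or complex. We prove that the local statistics of the eigenphases converge to those of the COE or CUE if and only if $M=N-|\mathrm{tr}\,\sigma|^2/N$ diverges, however slowly. Asymptotically, $M$ is $N$ times the spectral gap of the mean classical evolution. Tanner's gap criterion is therefore both necessary and sufficient for these graphs. The convergence includes all correlation functions and the form factor on the Heisenberg scale. It also holds for a typical single graph, with no average other than that over the wave number. For bounded $M$ we determine all possible limits.

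## I. Introduction

Quantum graphs have an exact trace formula, and numerically their spectra follow random matrix theory (RMT) [1]. Schanz and Smilansky [2] expressed the form factor as a sum over classes of isometric periodic orbits and evaluated this sum for a star with two bonds. After an average over the central scattering matrix, they obtained the form factor of the $2\times2$ circular unitary ensemble (CUE). They asked whether RMT emerges from such sums for large graphs.

Later work has shown that the answer depends on the graph. The matrix models of Killip and Nenciu [3] can be read as chains with specially tuned random vertices, and they give the circular ensembles exactly in every dimension. Large Neumann stars, in contrast, have the statistics of Šeba billiards [4]. Tanner [5] conjectured that RMT applies when the spectral gap of the classical evolution closes more slowly than $1/N$.

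Orbit expansions [6] and supersymmetry [7,8] support this picture, but they are not proofs [9]. The argument of [7] also needs a gap much larger than $N^{-1/2}$. Two rigorous results are closest to ours. Maltsev and Osman [10] find the RMT variance for two ensembles of graphs, on scales containing a power of $N$ levels. Che and Landon [11] prove local universality for sums of Haar-rotated Hermitian matrices with non-degenerate limiting spectra, which is the analogue of the case $M\asymp N$ below.

Here we pass from two bonds to $N$ and locate the onset of RMT exactly, on the scale of the level spacing. No assumption is made on the eigenvalues of the central scattering matrix. The main external input is the theorem of Bourgade and Huang [12] that loop equations characterise the sine processes, used also for random regular graphs in [13]. Our task is to verify these equations when back-scattering is almost total and $M$ grows arbitrarily slowly, so that not even a factor $\log N$ may be lost.

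Section II defines the model. Section III discusses its periodic orbits and states the theorems. Sections IV and V treat large and bounded $M$, respectively. Two moment estimates are proved in the Appendix.

## II. The Quantum Map of the $N$-star and its Classical Counterpart

### A. The quantum map

The star has $N\ge2$ bonds with rationally independent lengths $L_j$, Neumann conditions at the tips, and a unitary scattering matrix $\sigma$ at the centre. As in [2], its quantum map reduces to the $N\times N$ matrix
$$S=D\sigma,\qquad D=\mathrm{diag}(\omega_j),\qquad \omega_j=e^{2ikL_j}.$$
By the Kronecker–Weyl theorem, the average $\langle\cdot\rangle$ over $k$ equals the average over independent uniform phases $\omega_j$. In particular, $S$ and $e^{i\chi}S$ have the same law. We call this property *rotation invariance*.

Fix any diagonal unitary matrix $\Lambda=\mathrm{diag}(\lambda_a)$, and let
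$$\sigma=V\Lambda V^*,$$
where $V$ is Haar distributed on $O(N)$ ($\beta=1$) or on $U(N)$ ($\beta=2$). For $\beta=1$ the graph is time-reversal invariant. The average over both $k$ and $V$ is denoted by $\mathbb E$, and the corresponding $L^p$ norm by $\|\cdot\|_p$. Put
$$m=\frac{\mathrm{tr}\,\sigma}{N},\qquad \Delta=1-|m|^2,\qquad M=N\Delta=\sum_a|\lambda_a-m|^2 .$$

### B. The classical map

The classical transition probabilities are $|\sigma_{jl}|^2$. The fourth moments of a random unit vector give $\mathbb E|\sigma_{jj}|^2=1-M/(N+2/\beta)$, and the off-diagonal means are all equal. The mean evolution operator therefore has the eigenvalues $1$ and $1-\gamma$, where
$$\gamma=\frac{NM}{(N-1)(N+2/\beta)} .$$
Tanner's condition $N\gamma\to\infty$ for this operator is thus $M\to\infty$. For comparison, the Neumann star has $M\to4$.

## III. The Spectral Statistics

### A. The form factor and periodic orbits

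Let $K_\sigma(n)=\langle|\mathrm{tr}\,S^n|^2\rangle/N$. A periodic orbit is coded by a word $j_1\dots j_n$, and its isometry class by the vector $\mathbf q$ that counts the letters. As in [2],
$$K_\sigma(n)=\frac1N\sum_{\mathbf q}|\mathcal A_{\mathbf q}|^2,\qquad \mathcal A_{\mathbf q}=\sum_{\text{words in }\mathbf q}\sigma_{j_1j_2}\cdots\sigma_{j_nj_1}.$$
An orbit confined to one bond is alone in its class. Such orbits are known to spoil RMT for Neumann stars [4]. Keeping only them and using convexity gives, for every $\sigma$,
$$K_\sigma(n)\ge\frac1N\sum_j|\sigma_{jj}|^{2n}\ge(1-M/N)^n. \tag{1}$$

The same orbits show that the exact result of [2] cannot hold without an average over $\sigma$.

**Proposition.** *For $N\ge2$, no $\sigma\in U(N)$ satisfies $NK_\sigma(n)=\min(n,N)$ for all $n\ge1$.*

*Proof.* Let $\mathcal R$ be the ring generated by the entries of $\sigma$ and $\bar\sigma$, and let $p$ be prime. Cyclic shifts act freely on non-constant words of length $p$. Hence, modulo $p\mathcal R$,
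$$NK_\sigma(p)\equiv\sum_j|\sigma_{jj}|^{2p}\equiv\big(NK_\sigma(1)\big)^p .$$
The CUE values would give $N-1\in p\mathcal R$ for all $p>N$, so all these primes would be invertible in $\mathcal R$. But by the Nullstellensatz $\mathcal R$ maps into a number field. Its image is finitely generated, so only finitely many primes are invertible in it. ∎

For a single star, agreement with the CUE at all times can therefore only be asymptotic.

### B. The threshold and the crossover

Let $\theta_\alpha\in(-\pi,\pi]$ be the eigenphases of $S$. The unfolded spectrum
$$\mu_N=\sum_{\alpha}\sum_{n\in\mathbb Z}\delta_{N\theta_\alpha/2+\pi Nn}$$
is a stationary point process of intensity $1/\pi$ for each $\sigma$. Let $\mathrm{Sine}_\beta$ be the local limit of the COE ($\beta=1$) or CUE ($\beta=2$) at this intensity. Let $K^{(\beta)}(\tau)$ be its form factor [14], which satisfies $K^{(\beta)}(\tau)\le2\tau$.

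**Theorem 1.** *Let $\beta\in\{1,2\}$, let $\Lambda=\Lambda_N$ be any sequence, and let $N\to\infty$.*

*(i) If $M\to\infty$, then $\mu_N$ converges in distribution to $\mathrm{Sine}_\beta$, and all correlation functions converge weakly. Moreover, for $0\le\tau_1<\tau_2$,*
$$\frac1N\sum_{\tau_1N<n\le\tau_2N}\mathbb E K_\sigma(n)\longrightarrow\int_{\tau_1}^{\tau_2}K^{(\beta)}(\tau)\,d\tau .$$

*(ii) If $M\to\infty$, the same limits hold for the $k$-average alone, in probability with respect to $V$.*

*(iii) If $M\not\to\infty$, then $\mu_N$ does not converge to $\mathrm{Sine}_\beta$. This part also holds for every deterministic sequence of matrices $\sigma$.*

For bounded $M$, multiply $\sigma$ by a phase so that $m\ge0$, and set
$$\nu_N=\sum_a|\lambda_a-1|^2\delta_{\lambda_a}.$$
This measure has mass $2M/(1+m)$, so every subsequence has a weakly convergent subsequence.

**Theorem 2.** *If $\nu_N\to\nu$ weakly, then $\mu_N$ converges in distribution to a process that depends only on $\beta$ and $\nu$. For $\nu=0$ it is the Poisson process. For $\nu=\sum_{a=1}^n|e^{i\varphi_a}-1|^2\delta_{e^{i\varphi_a}}$ with all $e^{i\varphi_a}\ne1$, it consists of the zeros in $\zeta$ of*
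$$\det\Big[\mathrm{diag}\big(\cot\tfrac{\varphi_a}2\big)+\lim_{R\to\infty}\sum_{|x|\le R}\frac{g_xg_x^*}{x-\zeta}\Big]. \tag{2}$$
*Here $x$ runs over a Poisson process of intensity $1/\pi$, and the $g_x$ are independent standard Gaussian vectors in $\mathbb R^n$ ($\beta=1$) or $\mathbb C^n$ ($\beta=2$). Every other limit is a weak limit of the processes (2).*

The data $\nu$ resemble the parameters of the ergodic invariant measures on infinite Hermitian matrices [15].

## IV. The Random-Matrix Regime

### A. Resolvents and integration by parts

For $r=|z|\in(0,1)$, put $\eta=1-r^2$, $\kappa=N\eta$, and
$$G=(1-zS)^{-1},\qquad T=G-1,\qquad W=T\sigma^{-1}=\big((zD)^{-1}-\sigma\big)^{-1},$$
$$P=G+G^*-1=\eta\, GG^*,\qquad t=\mathrm{tr}\,T/N,\qquad w=\mathrm{tr}\,W/N .$$
The eigenvalues of $P$ are $\mathsf p_r(\theta_\alpha+\arg z)$, where $\mathsf p_r$ is the Poisson kernel. For $r\ge\frac12$ and $|\theta|\le\pi$, we have $\mathsf p_r(\theta)\asymp\eta/(\eta^2+\theta^2)$. Throughout, constants $C$ do not depend on $N$ or $\Lambda$.

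**Lemma 1.** *For every fixed $\sigma$ and every even $p\ge2$,*
$$\|t\|_p+\|w\|_p\le C\big(\sqrt{p/\kappa}+p/\kappa\big),$$
*with an absolute constant $C$.*

We now work in the eigenbasis of $\sigma$, with indices $a,b,c$. There $S=A\Lambda$ with $A=V^*DV$. Put $H=1+\Lambda W=\Lambda G\Lambda^*$.

**Lemma 2.** *For every even $p\ge 2$ and every $\kappa_0>0$ there is a constant $C$ such that $\|W_{ab}\|_p\le C\kappa^{-1/2}$ for all $a,b$, all $\Lambda$, and all $\kappa\in[\kappa_0,N/4]$.*

Both lemmas are proved in the Appendix.

We use integration by parts for Haar measure, a standard tool [16]. Let $\partial_X$ be the derivative along $A\mapsto e^{\epsilon X}Ae^{-\epsilon X}$, extended complex-linearly in $X$. Then $\mathbb E\,\partial_XF=0$ for smooth $F$, and
$$\partial_XW=GXW-WXH,\qquad \partial_X\bar F=\overline{\partial_{-X^*}F}. \tag{3}$$
Let $\vartheta=2/\beta-1$, and write $\partial_{ca}=\partial_X$ for $X=E_{ca}-\vartheta E_{ac}$, where $E_{ca}$ are the matrix units. For $\beta=1$ we have $W^T=W$ and $G^T=H$. Summing $\mathbb E\,\partial_{ca}(W_{cb}F)=0$ over $c$ therefore gives
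$$\mathbb E\Big[\big(N(1+t)W_{ab}-NwH_{ab}-\vartheta(\Lambda W^2-W\Lambda W)_{ab}\big)F+\sum_cW_{cb}\,\partial_{ca}F\Big]=0. \tag{4}$$

### B. Ergodicity of the eigenvectors

Choose orthonormal eigenvectors $\psi_\alpha$ of $S$ that are unchanged under $S\mapsto e^{i\chi}S$. Put $\Lambda_0=\Lambda-m=\mathrm{diag}(\xi_a)$ and $Y_{\alpha\alpha'}=\psi_\alpha^*\Lambda_0\psi_{\alpha'}$. Then
$$\sum_a\xi_a=0,\qquad \sum_{\alpha,\alpha'}|Y_{\alpha\alpha'}|^2=M .$$
The key estimate shows that $Y_{\alpha\alpha}$ is typically much smaller than $\Delta$. As in proofs of quantum ergodicity, it is obtained from a time correlation function. Differences of eigenphases are measured on the circle.

**Lemma 3.** *Let $M\ge1$, $N\ge16$ and $\eta=\sqrt M/N$. Then*
$$\mathbb E\sum_{|\theta_\alpha-\theta_{\alpha'}|\le\eta}|Y_{\alpha\alpha'}|^2\le C\eta M .$$

*Proof.* Here $\kappa=\sqrt M$. Since $\mathsf p_{r^2}(\theta)\ge1/(C\eta)$ for $|\theta|\le\eta$, it suffices to show that $\mathcal Q\le CM$, where
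$$\mathcal Q=\mathbb E\sum_{\alpha,\alpha'}\mathsf p_{r^2}(\theta_\alpha-\theta_{\alpha'})|Y_{\alpha\alpha'}|^2=\sum_{n\in\mathbb Z}r^{2|n|}\,\mathbb E\,\mathrm{tr}(S^n\Lambda_0S^{-n}\Lambda_0^*).$$
By rotation invariance, the terms with $n\ge1$ sum to $\mathbb E\,\mathrm{tr}(T\Lambda_0T^*\Lambda_0^*)$. With $Q_{ab}=\mathbb E|W_{ab}|^2$, this gives
$$\mathcal Q=M+2\,\mathrm{Re}\sum_{a,b}\bar\xi_a\xi_bQ_{ab}.$$
Because $\sum_a\xi_a=0$,
$$\sum_{a,b}\bar\xi_a\xi_bQ_{ab}=\frac1{N^2}\sum_{a,a',b,b'}\bar\xi_a\xi_b\,(Q_{ab}-Q_{a'b}-Q_{ab'}+Q_{a'b'}). \tag{5}$$

Suppose first that the four indices are distinct. The law of $A$ is invariant under permutations. Hence $Q_{a'b}$ equals $Q_{ab}$ computed with $\lambda_a$ and $\lambda_{a'}$ exchanged, and likewise for $b,b'$. Carry out the two exchanges continuously along the shorter arcs of the unit circle. The bracket in (5) then becomes the integral of a mixed second derivative.

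With $\lambda_c=e^{i\varphi_c}$ we have
$$\partial W_{ab}/\partial\varphi_c=i\lambda_cW_{ac}W_{cb}. \tag{6}$$
The mixed derivative of $|W_{ab}|^2$ is thus a bounded sum of products of four entries of $W$ or $\bar W$. Lemma 2 holds for every $\Lambda$, so the bracket is at most $C|\xi_a-\xi_{a'}||\xi_b-\xi_{b'}|/\kappa^2$. Since $N^{-1}\sum_{a,a'}|\xi_a||\xi_a-\xi_{a'}|\le2M$, these terms contribute at most $CM^2/\kappa^2$.

The bracket vanishes if $a=a'$ or $b=b'$. In the remaining terms $\{a,a'\}$ meets $\{b,b'\}$. Their total weight $N^{-2}\sum|\xi_a||\xi_b|$ is at most $4M$, and $Q_{ab}\le C/\kappa$. Altogether,
$$\mathcal Q\le M+CM^2/\kappa^2+CM/\kappa\le CM .\qquad∎$$

### C. The loop equations

For non-real $\zeta$ define
$$\mathsf C(\zeta)=-i\,\frac{1+zS}{1-zS},\quad z=e^{-2i\zeta/N},\qquad s(\zeta)=\frac{\mathrm{tr}\,\mathsf C(\zeta)}N=\frac1N\sum_\alpha\cot\Big(\frac{\theta_\alpha}2-\frac\zeta N\Big).$$
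This is a Nevanlinna function with representing measure $\mu_N$. For $\mathrm{Im}\,\zeta<0$ we have $s=-i(1+2t)$. By Lemma 1 and Cauchy's formula, all moments of $s$ and $s'$ are bounded uniformly in $N$ on compact sets of non-real points.

Write $s_j=s(\zeta_j)$, $F=\prod_{j=2}^\ell s_j$, and $F_j$ for $F$ with the factor $s_j$ omitted. We use the following case of the bulk convergence criterion in [12, Sec. 1.1].

**Theorem (Bourgade–Huang).** *Let $\beta>0$ be rational. Consider a sequence of random Nevanlinna functions $s$ with finite moments, whose representing measures $\mu_N$ are point configurations. Suppose that, for every $\ell\ge1$,*
$$\mathcal E_N=\mathbb E\Big[\big(\vartheta s'(\zeta_1)+s_1^2+1\big)F+\frac2\beta\sum_{j=2}^\ell F_j\,\partial_{\zeta_j}\frac{s_1-s_j}{\zeta_1-\zeta_j}\Big]\longrightarrow0$$
*uniformly on compact sets of non-real $\zeta_1,\dots,\zeta_\ell$. Then $\mu_N$ converges in distribution, in the vague topology, to $\mathrm{Sine}_\beta$.*

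We shall prove that $\mathcal E_N=O(M^{-1/12})$. By complex conjugation we may assume $\mathrm{Im}\,\zeta_1<0$. The matrices $G,T,W,P$ are taken at the corresponding point $z$.

**An exact identity.** For functions $f,h$ of $S$, let
$$\Gamma(f,h)=\mathrm{tr}(fh)-\mathrm{tr}(f\Lambda h\Lambda^*).$$
Differentiation gives
$$\partial_Xs_j=\mathrm{tr}\,X(J_j-\Lambda J_j\Lambda^*),\qquad J_j=\tfrac i2\,\partial_{\zeta_j}\mathsf C(\zeta_j).$$
The matrix $J_j-\Lambda J_j\Lambda^*$ is traceless. For $\beta=1$ it is also antisymmetric, because $S^T=\Lambda S\Lambda^*$. Set $b=a$ in (4), multiply by $\lambda_a$, and sum over $a$. The result is
$$\mathbb E\Big[\big(\mathrm{tr}\,G\,\mathrm{tr}\,T-Nw\,\mathrm{tr}(G\Lambda)+\vartheta\,\Gamma(T,T)\big)F+\frac2\beta\sum_{j\ge2}\Gamma(G,J_j)F_j\Big]=0. \tag{7}$$
Inserting $\Lambda=m+\Lambda_0$ gives
$$\mathrm{tr}\,G\,\mathrm{tr}\,T-Nw\,\mathrm{tr}(G\Lambda)=\Delta\,\mathrm{tr}\,G\,\mathrm{tr}\,T-m\,\mathrm{tr}\,G\,\mathrm{tr}(T\Lambda_0^*)-Nw\,\mathrm{tr}(T\Lambda_0), \tag{8}$$
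$$\Gamma(f,h)=\Delta\,\mathrm{tr}(fh)-m\,\mathrm{tr}(fh\Lambda_0^*)-\bar m\,\mathrm{tr}(fh\Lambda_0)-\mathrm{tr}(f\Lambda_0h\Lambda_0^*). \tag{9}$$

**The main terms.** Multiply (7) by $-4/(\Delta N^2)$. The terms of (8) and (9) that carry the factor $\Delta$ become
$$-4N^{-2}\,\mathrm{tr}\,G\,\mathrm{tr}\,T=s_1^2+1,\qquad -4N^{-2}\,\mathrm{tr}\,T^2=s'(\zeta_1)+4t/N,$$
$$-4N^{-2}\,\mathrm{tr}(GJ_j)=\partial_{\zeta_j}\frac{s_1-s_j}{N\tan((\zeta_1-\zeta_j)/N)}-\frac iN s'(\zeta_j).$$
The last line uses $G=(1+i\mathsf C(\zeta_1))/2$ and the identity $\cot u\cot v+1=(\cot u-\cot v)\cot(v-u)$. These terms therefore add up to $\mathcal E_N+O(1/N)$.

**The error terms.** Let $d_\alpha=1+N|\theta_\alpha|$. The eigenvalues of $G$, $T$ and $J_j$ are bounded by $CN/d_\alpha$. After the same multiplication, the other terms of (8) and (9) are thus bounded by $C(1+|t|+|w|)(Z_1+Z_2+Z_3)$, where
$$Z_1=\sum_\alpha\frac{|Y_{\alpha\alpha}|}{\Delta\, d_\alpha^2},\qquad Z_2=\sum_{\alpha,\alpha'}\frac{|Y_{\alpha\alpha'}|^2}{\Delta\, d_\alpha d_{\alpha'}},\qquad Z_3=\frac{|\mathrm{tr}(T\Lambda_0)|+|\mathrm{tr}(T\Lambda_0^*)|}{M}.$$
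The quantities $t,w,F,F_j$ have bounded moments of all orders. By Hölder's inequality it suffices to bound each $Z_i$ in $L^{3/2}$. Let $P_0$ be $P$ at the point $z=\sqrt{1-1/N}$. Its eigenvalues are comparable to $N/d_\alpha^2$.

*The term $Z_1$.* The average of $d_\alpha^{-2}$ over rotations is at most $C/N$. Lemma 3 then gives
$$\mathbb E\sum_\alpha\frac{|Y_{\alpha\alpha}|^2}{\Delta^2d_\alpha^2}\le\frac{CM^{3/2}}{N^2\Delta^2}=CM^{-1/2}.$$
Also, $\sum_\alpha d_\alpha^{-2}\le C\,\mathrm{tr}P_0/N$ has bounded moments by Lemma 1. The Cauchy–Schwarz and Hölder inequalities yield $\|Z_1\|_{3/2}\le CM^{-1/4}$.

*The term $Z_2$.* The average of $1/(d_\alpha d_{\alpha'})$ over rotations is at most $CN^{-1}(1+N|\theta_\alpha-\theta_{\alpha'}|)^{-1/2}$. Apply Lemma 3 to the pairs at distance at most $\sqrt M/N$, and use $\sum|Y_{\alpha\alpha'}|^2=M$ for the others. This gives $\mathbb EZ_2\le CM^{-1/4}$.

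Next, since $\Lambda_0$ is normal,
$$Z_2\le\sum_\alpha\frac{\|\Lambda_0\psi_\alpha\|^2}{\Delta\, d_\alpha^2}\le\frac CM\sum_a|\xi_a|^2(P_0)_{aa}.$$
Hence $\|Z_2\|_2\le C$ by Lemma 2. Interpolation gives $\|Z_2\|_{3/2}\le CM^{-1/12}$.

*The term $Z_3$.* Replace $S$ by $e^{i\chi}S$. As a function of $\chi$, $\mathrm{tr}(T\Lambda_0)$ is the positive-frequency part of $\mathrm{tr}(P\Lambda_0)$. Moreover $|\mathrm{tr}(P\Lambda_0)|\le CMZ_1$. Both facts also hold with $\Lambda_0^*$. By the theorem of M. Riesz, the projection onto positive frequencies is bounded on $L^{3/2}$ of the circle. Rotation invariance thus gives $\|Z_3\|_{3/2}\le C\|Z_1\|_{3/2}$.

This proves $\mathcal E_N=O(M^{-1/12})$.

### D. Proof of Theorem 1

(i) The Bourgade–Huang theorem gives convergence in distribution. For a bounded interval $I$ we have $\mu_N(I)\le C_I\,\mathrm{Im}\,s(i)$. All moments of $\mu_N(I)$ are therefore bounded, and the correlation functions converge.

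For $y>0$ put $\mathcal N_y(\mu)=\int y(x^2+y^2)^{-1}d\mu(x)$. At $\zeta=-iy$ we have $\mathcal N_y(\mu_N)=1+2\,\mathrm{Re}\,t$ and $\langle t^2\rangle=0$. Consequently
$$\frac1N\sum_{n\ge1}e^{-4yn/N}K_\sigma(n)=\langle|t|^2\rangle=\tfrac12\big\langle(\mathcal N_y(\mu_N)-1)^2\big\rangle. \tag{10}$$
The part of $\mathcal N_y$ that comes from $|x|>R$ has mean $O(1/R)$, and Lemma 1 gives uniform integrability. So whenever $\mu_N\to\mathrm{Sine}_\beta$, the mean of (10) tends to
$$\tfrac12\,\mathrm{Var}_{\mathrm{Sine}_\beta}\,\mathcal N_y=\int_0^\infty e^{-4y\tau}K^{(\beta)}(\tau)\,d\tau. \tag{11}$$
The continuity theorem for Laplace transforms completes (i).

(ii) Let $\Phi(\mu)$ be a bounded continuous function, a product of linear statistics with continuous compactly supported test functions, or $(\mathcal N_y-1)^2$. Let $\Phi_\infty$ be its mean under $\mathrm{Sine}_\beta$, and let $\Phi_R$ be its average over translations in $[0,R]$. Since $\mu_N$ is stationary for each $\sigma$,
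$$\mathbb E\big|\langle\Phi(\mu_N)\rangle-\Phi_\infty\big|\le\mathbb E\big|\Phi_R(\mu_N)-\Phi_\infty\big| .$$
By (i), the right side converges to the same expression for $\mathrm{Sine}_\beta$. This limit tends to zero as $R\to\infty$, because $\mathrm{Sine}_\beta$ is mixing under translations [17]. For the form factor, apply the continuity theorem along subsequences on which (10) converges almost surely for all rational $y>0$.

(iii) Suppose that $M\le M_0$ along a subsequence. By (1), the lower limit of (10) along it is at least $1/(4y+M_0)$. The right side of (11) is at most $1/(8y^2)$. For large $y$ these bounds are incompatible. Only (1) and Lemma 1 were used, and both hold for every fixed $\sigma$. ∎

## V. The Crossover Regime

We now prove Theorem 2. Linear combinations of the functions $x\mapsto\mathrm{Im}(x-\zeta)^{-1}$ are dense in $L^1(\mathbb R)$, and $\mu_N$ has intensity $1/\pi$. It therefore suffices to prove convergence of the finite-dimensional distributions of $s$. These are tight by Lemma 1.

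### A. Scatterers of fixed rank

Let $\Lambda=\mathrm{diag}(e^{i\varphi_1},\dots,e^{i\varphi_n},1,\dots,1)$, with $n$ and $e^{i\varphi_a}\neq1$ fixed. Let $V_n$ consist of the first $n$ columns of $V$. Let $s^0$ and $\mathsf C^0$ be $s$ and $\mathsf C$ for $\sigma=1$. The determinant formula for a perturbation of rank $n$ gives
$$s=s^0-\partial_\zeta\log\det\big[\mathrm{diag}(\cot\tfrac{\varphi_a}2)+V_n^*\mathsf C^0V_n\big]. \tag{12}$$

Write $V_n=\Xi(\Xi^*\Xi)^{-1/2}$, where $\Xi$ has independent standard Gaussian rows $g_j^*$. Since $\Xi^*\Xi/N\to1$, we may replace $V_n^*\mathsf C^0V_n$ by
$$\frac1N\sum_jg_jg_j^*\cot\frac{x_j-\zeta}N ,$$
with $x_j$ independent and uniform on $[-\pi N/2,\pi N/2]$. The points with $|x_j|\le R$ converge to a marked Poisson process. The remaining terms have mean and variance $O(1/R)$. The same argument applies jointly to the $\zeta$-derivative and to $s^0$.

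The limiting matrix is the one in (2). It is invertible for non-real $\zeta$, because its imaginary part is definite. Hence (12) converges in distribution. The poles of the limiting determinant cancel those of $s^0$, which leaves the zeros of (2). For $n=0$ the limit is the Poisson process.

### B. An invariance principle

Fix a smooth, compactly supported function $\Phi$, and put
$$\mathcal F(\varphi_1,\dots,\varphi_N)=\mathbb E\,\Phi\big(s(\zeta_1),\dots,s(\zeta_\ell)\big).$$
This function is symmetric, and it is invariant under a common shift of the $\varphi_a$.

Its partial derivatives up to third order are bounded uniformly in $N$. Indeed, by (6), the derivatives of $t$ are polynomials in the $\lambda_a$, in entries of $W$, and in entries of $W\Lambda W/N$. The last are bounded by $\sqrt{P_{aa}P_{bb}}/\kappa$, so Lemma 2 applies.

Split the phases as $(u,v)$, and let $|\cdot|$ denote the Euclidean norm. Suppose that $v$ and $v'$ both have sum zero, that $|v|=|v'|$, and that all their entries have modulus at most $\delta$. We claim that
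$$|\mathcal F(u,v)-\mathcal F(u,v')|\le C\delta|v|^2. \tag{13}$$

Permute $v'$ so that $v\cdot v'\ge0$, which is possible because the mean over permutations is zero. Join $v$ to $v'$ by an arc of a great circle. The arc has length at most $\pi|v|/2$, and all entries along it have modulus at most $2\delta$.

Consider two coordinates $a,b$ of $v$ at a point of the arc. By symmetry, $(\partial_a-\partial_b)\mathcal F$ vanishes when $v_a=v_b$. Hence
$$(\partial_a-\partial_b)\mathcal F=(v_a-v_b)\big[\tfrac12(\partial_a-\partial_b)^2\mathcal F+O(\delta)\big].$$
Changing the pair $(a,b)$ amounts to permuting at most four coordinates, each of which moves by $O(\delta)$. The bracket therefore equals $h+O(\delta)$, with $h$ independent of $a$ and $b$. Average over $b$, and use $\sum v_a=\sum\dot v_a=v\cdot\dot v=0$. This gives $|\dot v\cdot\nabla\mathcal F|\le C\delta|\dot v||v|$, and (13) follows.

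Now let $\nu_N\to\nu$, and choose a small $\delta$ such that $\nu$ has no atoms at $e^{\pm i\delta}$. Let $u$ collect the phases $\varphi_a\in(-\pi,\pi]$ with $|\varphi_a|>\delta$, and let $v$ collect the others. The number of phases in $u$ is eventually constant. These phases converge modulo $2\pi$, and $|v|^2$ converges too. Both limits are determined by $\nu$ and $\delta$.

Since $m\ge0$, we have $\sum\sin\varphi_a=0$, and hence $\sum v_a=O(1)$. A common shift by $O(1/N)$ therefore makes $\sum v_a=0$ without changing these limits.

Apply (13), with $2\delta$ in place of $\delta$, to
$$v'=(c,\dots,c,-c,\dots,-c,0,\dots,0).$$
Here the number of non-zero entries is fixed and large enough that $c\le\delta$. Up to an error $O(\delta)+o(1)$, $\mathcal F$ then equals its value for a scatterer of fixed rank that depends only on $\nu$ and $\delta$. That value converges by Section V A. Letting $\delta\to0$ proves Theorem 2. ∎

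## VI. Conclusions

For stars with isotropic central scattering, the single number $M$ decides whether the orbit sums of [2] reproduce RMT. If $M$ stays bounded, the orbits confined to one bond prevent it, and the limits are given by Theorem 2. If $M$ diverges at any rate, all local correlations are universal, already for a typical single graph. This covers, for example, a reflection in a random subspace of dimension $\log\log N$.

Some questions remain open here. Our results concern the eigenphases of the quantum map, and the form factor converges after averaging over a window in $n/N$. The eigenvectors of $\sigma$ are typical rather than explicit. Finally, the orbit sums were evaluated analytically, and a purely combinatorial derivation in the spirit of [2] is still missing.

## Appendix: Proofs of the Moment Estimates

### Proof of Lemma 1

We remove one phase at a time, an idea related to the proof of Minami estimates in [18]. Work in the bond basis.

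By Cramer's rule, $G_{jj}=(1-\omega_jc_j)^{-1}$ with $c_j$ independent of $\omega_j$. Since $P>0$, we have $\mathrm{Re}\,G_{jj}>\frac12$, so $|c_j|<1$. Thus $W_{jj}=z\omega_jG_{jj}$ and $T_{jj}=\omega_jc_jG_{jj}$ both have mean zero in $\omega_j$ and modulus at most $|G_{jj}|$.

Let $O$ be $1$ or $\sigma$, and put $\Sigma=\mathrm{tr}(WO)$. Let $\Sigma_j$ be the value of $\Sigma$ at $\omega_j=0$. The rank-one formula gives $\Sigma-\Sigma_j=(WOW)_{jj}/W_{jj}$. Row $j$ and column $j$ of $W$ have norm $r\sqrt{P_{jj}/\eta}$. Hence
$$|\Sigma-\Sigma_j|\le\frac{P_{jj}}{\eta|G_{jj}|}\le\frac2\eta .$$
With $\Phi(\Sigma)=\bar\Sigma|\Sigma|^{p-2}$, it follows that
$$\langle|\Sigma|^p\rangle=\sum_j\big\langle(WO)_{jj}\,[\Phi(\Sigma)-\Phi(\Sigma_j)]\big\rangle\le\frac p\eta\big\langle\mathrm{tr}P\;(|\Sigma|+2/\eta)^{p-2}\big\rangle .$$
Put $x=\|\Sigma/N\|_p$, and recall that $\mathrm{tr}P/N=1+2\,\mathrm{Re}\,t$. Hölder's inequality gives
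$$x^p\le(p/\kappa)(1+2\|t\|_p)(x+2/\kappa)^{p-2}.$$
So either $x\le2p/\kappa$ or $x^2\le e(p/\kappa)(1+2\|t\|_p)$. Taking $O=\sigma$ bounds $t$, and then taking $O=1$ bounds $w$. ∎

### Proof of Lemma 2

Work in the eigenbasis of $\sigma$, and put $U(p,\eta)=1+\max_{a,b}\|W_{ab}\|_p$. For given $a,b$, let $\rho$ be one plus the largest modulus of an entry of $W$ with both indices in $\{a,b\}$. The corresponding entries of $G$ and $H$ are at most $\rho$, and $P_{aa},P_{bb}\le2\rho$. Since $G$ is normal, the rows and columns $a,b$ of $G$, $H$ and $W$ have norm at most $\sqrt{2\rho/\eta}$.

*Step 1: comparing moments.* Use (4) with $F=\overline{W_{ab}}\,|W_{ab}|^{p-2}$. By (3), the vectors $(\partial_{ca}W_{ab})_c$ and $(\partial_{ca}\overline{W_{ab}})_c$ have norm at most $C\rho\sqrt{\rho/\eta}$. Also $|(\Lambda W^2-W\Lambda W)_{ab}|\le4\rho/\eta$. Therefore
$$\mathbb E|W_{ab}|^p\le\mathbb E\big[(|t|+|w|)\,\rho\,|W_{ab}|^{p-1}\big]+\frac{Cp}\kappa\,\mathbb E\big[\rho^2|W_{ab}|^{p-2}\big].$$
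For $p\le\kappa$, Hölder's inequality and Lemma 1 give
$$U(p,\eta)-1\le C_1\sqrt{p/\kappa}\;U(2p,\eta). \tag{A1}$$

*Step 2: comparing scales.* For $\eta\le\frac14$, let $z'$ have the same argument as $z$, with $1-|z'|^2=2\eta$. Then $|z-z'|\le\eta$ and $P(z)\le CP(z')$. The identity $G(z)-G(z')=(z-z')G(z)SG(z')$ yields
$$|W_{ab}(z)-W_{ab}(z')|\le C\sqrt{P_{aa}(z')P_{bb}(z')}\le C\rho(z').$$
Hence, for every $p$,
$$U(p,\eta)\le C_2\,U(p,2\eta). \tag{A2}$$
The constants $C_1,C_2\ge1$ are absolute.

*Step 3: iteration.* If $p/\kappa\le(2C_1C_2)^{-2}$, then (A1) and (A2) give
$$U(p,\eta)\le1+\tfrac12U(2p,2\eta).$$
Doubling both $p$ and $\eta$ preserves the ratio $p/\kappa$, so we can iterate until $\eta>\frac14$. There $\|W\|\le2/\eta\le8$. Consequently $U\le9$ at every stage, and
$$U(p,\eta)-1\le9C_1C_2\sqrt{p/\kappa}.$$
For the remaining range $\kappa_0\le\kappa<(2C_1C_2)^2p$, a bounded number of applications of (A2) leads to one of the two cases just treated. This bounds $U$ by a constant depending only on $p$ and $\kappa_0$, which completes the proof. ∎
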